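\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shJ}{\mathcal{J}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\shW}{\mathcal{W}}
\newcommand{\shZ}{\mathcal{Z}}
\newcommand{\fom}{\mathfrak{m}}
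\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Bg}{Big}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Calabi--Yau manifolds with many moduli]
{The big cone conjecture and boundedness for\\ Calabi--Yau manifolds with many moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%===========================================================
\section*{Introduction}

Near a large complex structure limit, the moduli space of a Calabi--Yau
$n$-fold $X$ carries $h^{n-1,1}(X)$ canonical coordinates \cite{Mo93a},
\cite{De93}. For the toric degenerations of \cite{GS11}, Ruddat and Siebert
\cite{RS14} show that these are monomials indexed by tropical $1$-cycles.
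Under mirror symmetry the exponents become curve classes, and the directions
of degeneration become divisor classes.

Two finiteness problems lie behind this picture. For the charts given by
canonical coordinates to fit into a partial compactification, the cones of
divisors should be rational polyhedral up to symmetries. This led Morrison to
the \emph{cone conjecture} \cite{Mo93b}, later extended by Kawamata
\cite{Ka97}. For a classification, by tropical data or otherwise, there should
be only finitely many families in each dimension. This is Yau's
\emph{finiteness conjecture}.

The cone conjecture is known for surfaces \cite{To10} and abelian varieties
\cite{PS12}; for hyperk\"ahler manifolds see \cite{AV17}, and for rationally
connected pairs see \cite{RC26}. A proof in dimension three has been proposed
by Li, see \cite[\S6]{JS26}. Boundedness is known in the presence of a
polarization of bounded volume \cite{Bi23} or of suitable fibrations
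\cite{EFGMS25}. Recently Xu \cite{Xu26} bounded the Betti numbers for $n\le 4$
and part of the Hodge diamond in every dimension.

We prove the cone conjecture for the big cone, and the finiteness conjecture up
to birational equivalence, for all Calabi--Yau manifolds whose number of moduli
exceeds an explicit bound. No fibration, degeneration or projective model is
assumed.

By a \emph{Calabi--Yau manifold} we mean a complex projective manifold $X$ of
dimension $n$ with $\omega_X\cong\shO_X$ and holonomy $SU(n)$. The last
condition holds if $X$ is simply connected and $h^{i,0}=0$ for $0<i<n$. Let
$N^1(X)$ be the lattice of numerical divisor classes, and let $\Bg^+(X)$ be the
convex hull of the rational pseudoeffective classes. Its interior is the big
cone. Birational self-maps of $X$ are isomorphisms in codimension one, so
$\Bir(X)$ acts on $N^1(X)$ and preserves $\Bg^+(X)$. Set
\[
N(n)=(n+1)\binom{5n^2+20n+31}{n}.
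\]

\begin{theorem}
\label{main}
Let $X$ be a Calabi--Yau manifold of dimension $n\ge5$ with
$h^{n-1,1}(X)>N(n)$.
\begin{enumerate}
\item
The action of $\Bir(X)$ on $\Bg^+(X)$ has a rational polyhedral fundamental
domain.
\item
The group $\Bir(X)$ is finitely presented. Up to $\Bir(X)$ and birational
equivalence of the base, there are only finitely many fibrations on the
minimal models of $X$.
\item
The manifold $X$ is birational to a member of a bounded family that depends
only on $n$. Only finitely many Hodge diamonds occur for such $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \S\ref{subsec-proof-main}.
\end{proof}

\begin{example}[Size of the bound]
We have $\log N(n)\sim n\log n$, whereas the number of moduli can be doubly
exponential in $n$. Let $s_0=2$, $s_{i+1}=s_i^2-s_i+1$ and $e=2s_n-2$. The
hypersurface
\[
x_0^{s_0}+\ldots+x_{n-1}^{s_{n-1}}+y^e+z^e=0
\quad\text{in}\quad \PP(e/s_0,\ldots,e/s_{n-1},1,1)
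\]
from \cite{ETW22} has a projective crepant resolution \cite{Si25}. The
monomials of degree $e$ in $x_{n-2},x_{n-1},y,z$ alone contribute about
$e\,s_{n-1}s_{n-2}/6$ to $h^{n-1,1}$. For $n=5$ this is more than
$8\cdot10^{10}$, while $N(5)<5.3\cdot10^{10}$. For $n=6$ it is more than
$10^{22}$, while $N(6)<1.3\cdot10^{13}$.
\end{example}

The proof rests on the following notion.

\begin{definition}[Minimal classes]
A big class $D\in N^1(X)$ is \emph{minimal} if there is no non-zero
pseudoeffective class $A\in N^1(X)$ such that $D-A$ is big.
\end{definition}

Birational boundedness follows if one minimal class has bounded volume. We will
see that the cone conjecture for the big cone follows if all of them do. Both
are provided by the next result.

\begin{theorem}
\label{volume}
For each $n\ge 5$ there is a constant $v(n)$ with the following property. If a
Calabi--Yau $n$-fold $X$ has a minimal class of volume greater than $v(n)$,
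then $h^{n-1,1}(X)\le N(n)$.
\end{theorem}

\begin{proof}
This is carried out in \S\S\ref{sec-setup}--\ref{sec-volume}.
\end{proof}

\begin{remark}[Other Hodge numbers]
Both theorems hold with $h^{n-1,1}$ replaced by any $h^{n-i,1}$ with $0<i<n$,
in particular by the Picard number. One then replaces $N(n)$ by the bound in
Theorem~\ref{general}.
\end{remark}

\begin{remark}[What is not proved]
We do not settle either conjecture for manifolds with few moduli, and we obtain
nothing in dimensions three and four. Theorem~\ref{main}(1) concerns the big
cone. To deduce the versions for the nef and movable cones by \cite{GLSW24},
one needs in addition that the rays of the fundamental domain are effective and
that good minimal models exist.
\end{remark}

\begin{remark}[Origin of the methods]
Theorem~\ref{volume} and \cite{Bi23} imply that $h^{n-1,1}$ is bounded. For
statements of this kind priority belongs to \cite{Xu26}, where Birkar's theorem
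in bounded volume and estimates along the diagonal also appear. The point here
is that the estimate applies to every minimal class, with a threshold far below
the known examples. Frobenius pushforwards serve as a substitute for roots of a
polarization; for related uses of Frobenius see \cite{La04}, \cite{MS14},
\cite{LLPZ26}. We also use Viehweg's fibre product trick \cite{Vi83}, the
differentiation of families of sections from \cite{EKL95}, and Looijenga's
theory of convex cones \cite{Lo14}. The use of periods in \S\ref{sec-orbits}
follows an idea of Szendr\H{o}i \cite{Sz99}; see \cite{Se26} for related
finiteness results.
\end{remark}

\begin{convention}
We write $A\preceq B$ if $B-A$ is pseudoeffective. The tangent and cotangent
bundles of a smooth variety are denoted $T$ and $\Omega$, and $\PP(T)$ is the
bundle of lines in $T$. Binomial coefficients with a real upper entry are
values of the corresponding polynomial.
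\end{convention}

%===========================================================
\section{Key example: the elliptic curve}

We first show how a polarization of large degree can give a bound that does not
depend on the degree. Let $E$ be an elliptic curve over an algebraically closed
field of characteristic $p$, and let $H$ be a line bundle of degree $d>0$. We
estimate $h^1(\shO_E)$ using only powers of $H$.

Let $F$ be the absolute Frobenius and $q=p^e$. Choose $k$ with $q<kd\le q+d$.
The bundle
\[
W=F^e_*H^k
\]
has rank $q$ and degree $kd$, and $H^1(W)=0$. For large $q$ its slope is close
to $1$, so it behaves like $q$ copies of a $d$th root of $H$. Its fibre at a
point $x$ is $H^k/\fom_x^qH^k$, which is generated by global sections. Choose
$\VV\subset H^0(W)$ mapping isomorphically onto this fibre. We obtain an exact
sequence
\[
0\lra\VV\otimes\shO_E\lra W\lra Q\lra0
\]
with $Q$ of length $kd$. Hence $q\cdot h^1(\shO_E)\le h^0(Q)\le q+d$. As
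$q\to\infty$ the degree drops out, leaving $h^1(\shO_E)\le1$.

To estimate $h^{n-1,1}(X)=h^1(T)$ in this way, we have to overcome three
obstacles.
\begin{enumerate}
\item
We need many maps from $T$ to a bundle $W$ of bounded slope. They come from
symmetric differentials, which are constructed in \S\ref{sec-diagonal}.
\item
These maps must not degenerate much along any divisor. For this and for (1) we
use that the class we start from is minimal.
\item
The sections of $Q$ are now controlled by its maximal slope rather than by its
degree. In \S\ref{sec-estimate} we bound this slope after replacing $\VV$ by a
generic subspace.
\end{enumerate}

%===========================================================
\section{Minimal models and general setup}
\label{sec-setup}

\subsection{Testing pseudoeffectivity}
Fix a Calabi--Yau manifold $X$ of dimension $n\ge5$. A \emph{minimal model} of
$X$ is a $\QQ$-factorial terminal projective variety $Y$ with $K_Y\sim0$,
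together with a birational map to $X$. This map is an isomorphism in
codimension one. It identifies Weil divisors and sections of reflexive sheaves,
and hence also volumes and pseudoeffective cones. The variety $Y$ is
Cohen--Macaulay and smooth in codimension two.

\begin{lemma}
\label{zariski}
For every big rational class $D$ there are a minimal model $Y$ and a nef
rational class $P\preceq D$ on $Y$ with $P^n=D\cdot P^{n-1}=\vol(D)$.
\end{lemma}

\begin{proof}
By \cite{BCHM10} there is a $D$-minimal model program $X\dashrightarrow Z$. The
variety $Z$ has canonical singularities and $K_Z\sim0$. The image $D_Z$ of $D$
is nef and has the same volume as $D$. Let $\pi:Y\to Z$ be a $\QQ$-factorial
terminalization and set $P=\pi^*D_Z$. On $Y$ the difference $D-P$ is effective
and $\pi$-exceptional.
\end{proof}

The next lemma is the form that the duality theorem of \cite{BDPP13} takes
here.

\begin{lemma}
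\label{test}
If a real class $A$ is not pseudoeffective, then $A\cdot H^{n-1}<0$ for some
ample divisor $H$ on some minimal model.
\end{lemma}

\begin{proof}
After adding a small ample class we may assume that $A$ is rational. Let $H_0$
be ample on $X$, and let $t_0>0$ be the least number for which $A+t_0H_0$ is
pseudoeffective. For rational $t>t_0$ apply Lemma~\ref{zariski} to $A+tH_0$,
and call its volume $v_t$. The Khovanskii--Teissier inequality on a common
resolution gives
\[
A\cdot P^{n-1}=v_t-tH_0\cdot P^{n-1}\le v_t-t_0(H_0^n)^{1/n}v_t^{(n-1)/n}.
\]
This is negative for $t$ near $t_0$, because $v_t\to0$. Now perturb $P$ to an
ample rational class.
\end{proof}

Let $H$ be ample on a minimal model. Miyaoka's theorem \cite{Mi87} says that,
after replacing $H$ by a large multiple, the restriction of $\Omega$ to the
intersection $\Gamma$ of $n-1$ general members of $|H|$ is nef. We call such a
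$\Gamma$ a \emph{test curve}. It may be chosen to avoid any given closed set of
codimension two and to meet any given dense open set. Since $\Omega|_\Gamma$
has degree zero, all $S^j\Omega|_\Gamma$ are semistable of degree zero.

\begin{lemma}
\label{subsheaf}
If $0\ne\shN\subsetneq S^m\Omega_X$ is saturated, then $-c_1(\shN)$ is
pseudoeffective and non-zero.
\end{lemma}

\begin{proof}
The degree of $\shN$ on a test curve is at most zero, so Lemma~\ref{test} gives
the first assertion. The bundle $S^m\Omega_X$ is Hermite--Einstein with
irreducible holonomy, hence stable. This gives the second.
\end{proof}

\subsection{The polarization attached to a minimal class}
Let $D$ be a minimal class and set $R=\frac12\vol(D)^{1/n}$. Take $Y$ and $P$
from Lemma~\ref{zariski}. Adding a small ample rational class to $P/2$ gives an
ample class $P'$ on $Y$ such that $(P')^n\ge R^n$ and $D-P'$ is big.

\begin{setup}
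\label{setup}
Let $H$ be a very ample multiple of $P'$, large enough to cut out test curves.
Let $U$ be the smooth locus of $Y$, and put
\[
d=(H^n)^{1/n},\qquad L=H/d.
\]
Thus $L^n=1$. Degrees and slopes on $Y$ and $U$ are taken with respect to
$L^{n-1}$. As $D-RL$ is big, the minimality of $D$ gives:
\begin{equation}
\label{gap}
\text{no non-zero class $A\in N^1(X)$ satisfies $0\preceq A\preceq RL$.}
\end{equation}
\end{setup}

%===========================================================
\section{From the diagonal to symmetric differentials}
\label{sec-diagonal}

We work in Setup~\ref{setup}. A section $f$ of $S^j\Omega\otimes H^k$ defines at
each $x\in U$ a form $f_x$ of degree $j$ on $T_x$, up to scale. We construct
such sections with $j$ comparable to $kd$. We then show that \eqref{gap} forces
the hypersurface $\dv f_x\subset\PP(T_x)$ to have very mild singularities.

\subsection{Counting sections}

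\begin{lemma}
\label{count}
Fix an integer $\lambda\ge1$. As $k\to\infty$, there are non-zero sections of
$H^{\lambda k}\boxtimes H^k$ on $Y\times Y$ that vanish along the diagonal to
order
\[
j\ge\Big(\frac{\lambda}{\lambda+1}-o(1)\Big)kd .
\]
\end{lemma}

\begin{proof}
Take a general flag of hyperplane sections of $U$ ending in a test curve
$\Gamma$, and filter sections by their successive orders of vanishing along the
flag. A semistable bundle of slope $s$ on a curve has no sections if $s<0$, and
otherwise has at most $s+1$ times its rank. Hence
\[
\frac{h^0(U,S^j\Omega\otimes H^k)}{\rk S^j\Omega}
\le\sum_{\alpha\in\NN^{n-1},\,|\alpha|\le k}\big((k-|\alpha|)d^n+1\big)
=(1+o(1))\frac{(kd)^n}{n!},
\]
uniformly in $j$. Now filter $H^0(H^{\lambda k})\otimes H^0(H^k)$ by the order
of vanishing along the diagonal of $U$. The $j$th graded piece embeds in
$H^0(U,S^j\Omega\otimes H^{(\lambda+1)k})$. If $j$ is the largest order that
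occurs, then
\[
\frac{(\lambda kd)^n}{n!}\cdot\frac{(kd)^n}{n!}
\le(1+o(1))\binom{j+n}{n}\frac{((\lambda+1)kd)^n}{n!}.\qedhere
\]
\end{proof}

\subsection{Singularities of a symmetric differential}

\begin{proposition}
\label{klt}
Let $m\ge1$ be an integer and $\kappa>0$, and assume
$R\ge m\kappa\binom{m+n-1}{n-1}$. Let $0\ne f\in H^0(U,S^j\Omega\otimes H^k)$
with $0<kd\le\kappa j$. Then $(\PP(T_x),\frac mj\dv f_x)$ is klt for general
$x\in U$.
\end{proposition}

\begin{proof}
Put $c=m/j$, and let $\shJ_x$ be the multiplier ideal of $c\dv f_x$ on
$\PP(T_x)$. Multiplier ideals commute with restriction to general fibres
\cite[Theorem~9.5.35]{Laz04}. So there is a saturated subsheaf
$\shN\subset S^m\Omega_X$ whose general fibre is $H^0(\shJ_x(m))$. Nadel
vanishing gives $H^i(\shJ_x(m-i))=0$ for $i>0$. Thus $\shJ_x(m)$ is globally
generated, and $\shN\ne0$. We claim that
\begin{equation}
\label{semipos}
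-c_1(\shN)\preceq (\rk\shN)\,ckH .
\end{equation}
The right-hand side is $\preceq RL$. Granting the claim, Lemma~\ref{subsheaf}
and \eqref{gap} therefore give $\shN=S^m\Omega_X$, which means that $\shJ_x$ is
trivial.

By Lemma~\ref{test} it suffices to check \eqref{semipos} on a test curve
$\Gamma$ in an arbitrary minimal model. We may assume that $\Gamma$ lies in the
open set where this model, $X$ and $Y$ agree and where $\shN$ is a subbundle.
Let $\PP_r\to\Gamma$ be the $r$-fold fibre product of $\PP(T|_\Gamma)$, and let
$\xi$ be the sum of the $r$ tautological classes. Then $\xi$ is nef and
relatively ample, and $K_{\PP_r}=-n\xi+K_\Gamma$. The product of the $r$ copies
of $f$ defines a divisor $\Delta\sim j\xi+rkH|_\Gamma$.

Let $A$ be a divisor on $\Gamma$ of degree $\lceil rck\,H\cdot\Gamma\rceil+2$.
The class
\[
(m\xi+K_\Gamma+A)-K_{\PP_r}-c\Delta=n\xi+(A-rckH|_\Gamma)
\]
remains ample after subtracting a fibre. By Nadel vanishing, every section of
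$\shJ(c\Delta)\otimes\shO(m\xi+K_\Gamma+A)$ on a general fibre extends to
$\PP_r$. By \cite[Proposition~9.5.22]{Laz04}, the space of sections on the
fibre over a general point $x$ is $\shN(x)^{\otimes r}$. Hence
$(\shN|_\Gamma)^{\otimes r}\otimes\shO(K_\Gamma+A)$ is generically generated by
global sections, and so
\[
r\,\frac{\deg\shN|_\Gamma}{\rk\shN}+\deg K_\Gamma+\deg A\ge0 .
\]
Dividing by $r$ and letting $r\to\infty$ proves the claim.
\end{proof}

\subsection{Two consequences}
The Seshadri constant of $L$ at a smooth point is at most $1$. The first
consequence is that this value is almost attained.

\begin{proposition}
\label{consequences}
Let $0<\delta<1$. If $R$ is large enough in terms of $n$ and $\delta$, then the
following statements hold.
\begin{enumerate}
\item
There are positive integers $k_0,j_0$ with $j_0\ge(1-\delta)k_0d$ such that
$H^{k_0}$ separates $j_0$-jets at a general point.
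\item
There are $x\in U$ and $f\in H^0(U,S^j\Omega\otimes H^{k})$, with $f_x\neq0$
and $0<kd\le(4+\delta)j$, such that for all $0<c<(n+1)/j$ the multiplier ideal
of $f_x^c$ on the affine space $T_x$ contains all linear forms.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose integers $\lambda\ge2$ and $m\ge n$ with
$(1-\frac1\lambda)(1-\frac{n-1}m)>1-\delta$. For large $k$, Lemma~\ref{count}
gives a section $s$ of $H^{\lambda k}\boxtimes H^k$ that vanishes along the
diagonal to exact order $j\ge(1-\frac1\lambda)kd$. In local coordinates,
\[
s(z,w)=f_z(w-z)+O(|w-z|^{j+1}),
\]
where $f$ is a non-zero section of $S^j\Omega\otimes H^{(\lambda+1)k}$. Apply
Proposition~\ref{klt} with $\kappa=2(\lambda+1)$. For general $x$, it shows
that all multiplicities of $\dv f_x$ are at most $l=\lfloor(n-1)j/m\rfloor$. By
Euler's formula, the derivatives $\partial^\alpha f_x$ with $|\alpha|=l$ have
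no common zero in $\PP(T_x)$.

Now $(\partial_z^\alpha s)(x,\cdot)$ is a global section of $H^k$. It vanishes
to order at least $j-l$ at $x$, and its term of degree $j-l$ is
$\pm\partial^\alpha f_x$. Given an irreducible curve $C$ through $x$, choose
$\alpha$ such that this term does not vanish on the tangent cone of $C$. The
section then does not vanish on $C$, so $kH\cdot C\ge(j-l)\mult_xC$. Hence the
Seshadri constant of $L$ at $x$ exceeds $1-\delta$. The assertion follows from
\cite[Theorem~5.1.17]{Laz04}, since separation of jets is an open condition.

(2) Lemma~\ref{count} with $\lambda=1$ gives, as a leading term along the
diagonal, a non-zero section $f$ of some $S^j\Omega\otimes H^k$ with
$kd\le(4+\delta)j$. Apply Proposition~\ref{klt} with $\kappa=5$ and $m=n+1$.
Then $(\PP(T_x),c\dv f_x)$ is klt for general $x$. A log resolution of $f_x$ on
$T_x$ is obtained by blowing up the origin and pulling back a log resolution
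from $\PP(T_x)$. Only the first exceptional divisor can impose a condition on
the multiplier ideal. Its discrepancy is $n-1-cj>-2$, so linear forms satisfy
this condition.
\end{proof}

%===========================================================
\section{Estimate of the first cohomology}
\label{sec-estimate}

This section is independent of the previous ones. Let $Y$ be a normal
projective variety of dimension $n$ over an algebraically closed field $\Bbbk$
of any characteristic, and let $U$ be a smooth open subset whose complement has
codimension at least two. Degrees are taken with respect to a real multiple $L$
of an ample class. We assume that there are $\tau>0$ and a dense open set
$U'\subset U$ such that
\begin{equation}
\label{mult}
\mult_xZ\le\tau\deg Z
\end{equation}
for all $x\in U'(\Bbbk)$, all field extensions $K/\Bbbk$ and all effective
divisors $Z$ on $U_K$. Note that $U'(\Bbbk)$ is dense in $U_K$. For $s>0$ put
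\[
\beta(s)=(n+1)\binom{(1+\frac1n)\tau s+n}{n}.
\]
This is an increasing convex function.

\subsection{Sections of a torsion-free sheaf}
We need a bound of Le Potier--Simpson type in which no very ample divisor
appears.

\begin{lemma}
\label{h0}
If $Q$ is torsion-free on $U_K$ and $\mu_{\max}(Q)\le s$ with $s>0$, then
$h^0(Q)\le\beta(s)\rk Q$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset H^0(Q)$ be a non-zero finite-dimensional subspace, and let
$Q'$ be the subsheaf it generates. We show that $\dim\Sigma\le\beta(s)\rho$ by
induction on $\rho=\rk Q'$.

Put $J=\lceil(1+\frac1n)\tau s\rceil$ and choose $x\in U'(\Bbbk)$ at which $Q'$
is locally free. The subspace $\Sigma'\subset\Sigma$ of sections of
$\fom_x^JQ'$ has codimension at most
\[
\rho\binom{J+n-1}n\le\frac{\rho\,\beta(s)}{n+1}.
\]
Suppose that $\Sigma'$ generates a subsheaf of rank $\rho'$. A suitable wedge
product of $\rho'$ sections from $\Sigma'$ and $\rho-\rho'$ sections from
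$\Sigma$ is a non-zero section of $\det Q'$. Its divisor has degree at most
$s\rho$ and multiplicity at least $J\rho'$ at $x$. So \eqref{mult} gives
$\rho'\le\frac n{n+1}\rho$. By induction
$\dim\Sigma'\le\frac n{n+1}\beta(s)\rho$, and the claim follows.
\end{proof}

\subsection{Generic cokernels}

\begin{proposition}
\label{h1}
Let $G$ and $W$ be vector bundles on $U$, with $G$ of rank $g$ and degree zero.
Let $\VV\subset\Hom(G,W)$ be a subspace of dimension $M$, and let $\mu>0$.
Assume that
\begin{enumerate}
\item
$H^1(U,W)=0$, and $\mu_{\max}(W_K)\le\mu$ for all field extensions $K/\Bbbk$;
\item
the map $\VV\otimes G\to W$ is generically an isomorphism;
\item
at a general point of any prime divisor, the induced map on fibres has a kernel
of dimension at most $M/(2g)$.
\end{enumerate}
Put $\mu'=(1+\frac1n)\mu$. Then for every integer $r\ge1$ with $(n+1)gr<M$,
\[
h^1(U,G)\le\frac{gM}r\,\beta(\mu')+\frac n{n+1}\,\beta\big((g+1)\mu'\big).
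\]
\end{proposition}

\begin{proof}
Let $s_1,\ldots,s_M$ be a basis of $\VV$. We extend scalars to the rational
function field $K=\Bbbk(t_{ab})$, where $1\le a\le r$ and $1\le b\le M$, and
drop $K$ from the notation. The maps $v_a=\sum_bt_{ab}s_b$ embed $G^{\oplus r}$
in $W$. Let $W_0$ be the image and $Q=W/W_0$. By (1),
\begin{equation}
\label{connecting}
r\cdot h^1(U,G)\le h^0(Q).
\end{equation}

\emph{Step 1: $Q$ is torsion-free.}
Choose a general $\Bbbk$-point $y$ on each component of the divisor where
$\VV\otimes G\to W$ degenerates. By (3), the kernel at $y$ lies in
$\VV_y\otimes G(y)$ for a subspace $\VV_y$ of dimension at most $M/2$, defined
over $\Bbbk$. Since $r\le M/2$, the span of the $v_a$ meets $\VV_y\otimes K$
trivially. So $W_0$ is a subbundle outside codimension two. Being locally free,
it is saturated.

\emph{Step 2: the part of large slope has small rank.}
Let $Q_2=W_2/W_0$ be the step of the Harder--Narasimhan filtration of $Q$ that
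collects the slopes greater than $\mu'$. Then $\mu_{\max}(W/W_2)\le\mu'$, and
\begin{equation}
\label{HN}
\mu'\rk Q_2\le\deg Q_2=\deg W_2\le\mu(\rk Q_2+gr).
\end{equation}
Hence $\rk Q_2\le ngr$ and $\rk W_2\le(n+1)gr<M$. At a general point $x$ we
have $W(x)=\bigoplus_bs_b(G(x))$, so $W_2(x)$ cannot meet all $M$ summands
non-trivially. Fix $b$ such that the map $\bar s:G\to W/W_2$ induced by $s_b$
is injective.

\emph{Step 3: $\mu_{\max}(Q)\le(g+1)\mu'$.}
Suppose that the maximal destabilizing subsheaf $Q_1=W_1/W_0$ has slope
$\sigma>(g+1)\mu'$. Then $W_1\subset W_2$. Because $W$ is defined over $\Bbbk$,
the derivation $\partial/\partial t_{ab}$ acts on its local sections. By the
Leibniz rule it induces an $\shO$-linear map
\[
\phi_a:W_1\lra W/W_2 .
\]
This map satisfies $\phi_a\circ v_a=\bar s$, and $\phi_a\circ v_{a'}=0$ for
$a'\ne a$. Thus the image $I_a$ of $\phi_a$ contains $\bar s(G)$, and
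$I_a/\bar s(G)$ is a quotient of the semistable sheaf $Q_1$. If this quotient
has rank $t$, then
\[
t\sigma\le\deg I_a\le(g+t)\mu',
\]
which forces $t=0$.

So every $I_a$ lies in the saturation $\tilde G$ of $\bar s(G)$ in $W/W_2$. The
zero divisor $Z$ of $\det G\to\det\tilde G$ has degree at most $g\mu'$, and
$\tilde G\subset G(Z)$ by Cramer's rule. The $\phi_a$ therefore combine to a map
\[
\phi:W_1\lra G(Z)^{\oplus r}=W_0(Z)
\]
whose restriction to $W_0$ is the inclusion. Subtracting $\phi$ from the
inclusion $W_1\subset W(Z)$ gives a map $Q_1\to W(Z)$. It is injective, since
its composition with $W(Z)\to Q(Z)$ is. Hence
$\sigma\le\mu+g\mu'<(g+1)\mu'$, a contradiction.

\emph{Step 4: conclusion.}
Apply Lemma~\ref{h0} to the Harder--Narasimhan factors of $Q$. For
$\mu'\le s\le(g+1)\mu'$, convexity gives
\[
\beta(s)\le\beta(\mu')+\frac{s-\mu'}{g\mu'}\,\beta\big((g+1)\mu'\big).
\]
By \eqref{HN} we have $\deg Q_2-\mu'\rk Q_2\le\mu gr$. Summing over the factors
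and using $\rk Q\le gM$, we find
\[
h^0(Q)\le gM\,\beta(\mu')+\frac{\mu r}{\mu'}\,\beta\big((g+1)\mu'\big).
\]
Together with \eqref{connecting} this proves the proposition.
\end{proof}

%===========================================================
\section{Minimal classes have bounded volume}
\label{sec-volume}

\begin{theorem}
\label{general}
Let $0<i<n$, $g=\binom ni$ and $\nu>(1+\frac1n)^2\big(n+4i(n+1)\big)$. If $X$
has a minimal class whose volume is large enough in terms of $n$ and $\nu$,
then
\[
h^{n-i,1}(X)\le(n+1)^2g^2\binom{\nu+n}n+n\binom{(g+1)\nu+n}n .
\]
\end{theorem}

We apply Proposition~\ref{h1} to $G=\bigwedge^iT\cong\Omega^{n-i}$ in positive
characteristic. Fix $0<\delta<1$ so small that
\[
\tau=(1-\delta)^{1-n},\qquad
\mu=\frac n{1-\delta}+i(4+\delta)(n+1)+\delta
\]
satisfy $(1+\frac1n)^2\tau\mu\le\nu$. In Setup~\ref{setup}, assume that
$R\ge2g^2\mu$ and that Proposition~\ref{consequences} applies. These are the
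only conditions on the volume. All later choices may depend on $X$ and $D$.

Take $k_0,j_0$ and $f,x,j,k$ from Proposition~\ref{consequences}. Choose
$m_0\ge 1$ such that $\Omega\otimes H^{m_0}$ is generated at $x$ by its sections
on $U$. Then choose a positive rational number $c<(n+1)/j$ with
\begin{equation}
\label{choice-c}
i\,m_0d\,(n+1-cj)<\delta/2 .
\end{equation}

\subsection{Reduction modulo $p$}
Spread out all data, including a common resolution of $X$ and $Y$, over the
spectrum $\shS$ of a finitely generated subring of $\CC$. We shrink $\shS$
finitely many times. Let $t$ be a geometric point over a closed point of
$\shS$, with residue field $\Bbbk$ of large characteristic $p$. Then $Y_t$ is
normal and Cohen--Macaulay, $U_t$ is smooth with trivial canonical bundle, and
$Y_t\setminus U_t$ has codimension at least three.

\begin{lemma}
\label{compare}
We have $h^{n-i,1}(X)\le h^1(U_t,G)$.
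\end{lemma}

\begin{proof}
By semicontinuity it suffices to bound $h^1(X_t,\Omega^{n-i})$. Let $\tilde U$
be the preimage of $U_t$ in the common resolution, with its projection
$\pi:\tilde U\to U_t$. The map
\[
\Omega^{n-i}_{\tilde U}={\textstyle\bigwedge^i}T_{\tilde U}\otimes\omega_{\tilde U}
\lra\pi^*{\textstyle\bigwedge^i}T_{U_t}\otimes\omega_{\tilde U}
\]
and the trace $R\pi_*\omega_{\tilde U}\to\omega_{U_t}$ give the second arrow in
\[
H^1(X_t,\Omega^{n-i})\lra H^1(\tilde U,\Omega^{n-i})\lra H^1(U_t,\Omega^{n-i}).
\]
The composition commutes with restriction to an open set that is common to all
three varieties and whose complement in $X_t$ has codimension at least two.
This restriction is injective on $H^1(X_t,\Omega^{n-i})$.
\end{proof}

\begin{lemma}
\label{small}
If $Z\sim_\QQ (b/d)H$ is an effective divisor on $Y_t$, then all its
coefficients are at most $b/R$.
\end{lemma}

\begin{proof}
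Since $\deg Z=b$, we need only consider prime divisors $S$ with $\deg S<R$. In
characteristic zero, the non-zero effective divisors $S$ of degree less than
$R$ lie in finitely many numerical classes. By \eqref{gap} and
Lemma~\ref{test}, there is a finite list of polarized minimal models $(Y',H')$
such that each of these divisors satisfies
\begin{equation}
\label{witness}
S\cdot(H')^{n-1}>R\,L\cdot(H')^{n-1}>0
\end{equation}
for some member of the list. We include the list among the data spread out over
$\shS$.

The prime divisors of degree less than $R$ on the geometric fibres of the family
$Y\to\shS$ form a bounded family \cite[Lemme~2.5]{Gr61}. Stratify its parameter
scheme so that the degrees on $Y$, and those of the strict transforms on each
$Y'$, are constant on strata. Shrink $\shS$ so that every stratum dominates it.
Every stratum then has a complex point over $\operatorname{Spec}\CC\to\shS$.
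Hence \eqref{witness} also holds for the prime divisors of degree less than $R$
on $Y_t$. If such an $S$ has coefficient $a$ in $Z$, then
\[
aR\,L\cdot(H')^{n-1}\le Z\cdot(H')^{n-1}=b\,L\cdot(H')^{n-1}.\qedhere
\]
\end{proof}

On a dense open set $U'\subset U_t$, the bundle $H^{k_0}$ separates $j_0$-jets.
Multiplying sections shows that $H^l$ separates $j_0\lfloor l/k_0\rfloor$-jets
there. For a prime divisor $Z$ through $y\in U'(\Bbbk)$, over any extension
field, compare the growth of $h^0(Z,H^l)$ with the Hilbert--Samuel function of
$Z$ at $y$. This gives $\deg Z\ge(1-\delta)^{n-1}\mult_yZ$, which is
\eqref{mult}.

\subsection{Construction of $\VV$ and $W$}
Keep $t$ fixed, and let $q=p^e$ be large. Let $F$ be the absolute Frobenius of
$U_t$. As $\det\Omega$ is trivial, the trace of the relative Frobenius of the
vector bundle $T\to U_t$ gives a map of bundles
\[
\operatorname{tr}:S^{(n+1)q-n}\Omega\lra F^{e*}\Omega .
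\]
In a frame $z_1,\ldots,z_n$ of determinant one, it sends
$(z_1\cdots z_n)^{q-1}z_a^q$ to $F^{e*}z_a$ and all other monomials to zero.

By \cite[Theorem~6.8]{HY03}, after shrinking $\shS$, the multiplier ideal of
$f_x^c$ reduces to the test ideal of $f_x^c$. For $q\gg0$, the test ideal is
the image of the principal ideal $(f_x^{\lceil cq\rceil})$ under the trace of
the $e$th Frobenius of the affine space $T_x$ \cite[\S2]{BMS08}. It contains
all linear forms, by Proposition~\ref{consequences}(2). Taking homogeneous
parts, we see that
\[
S^l\Omega\lra F^{e*}\Omega\otimes H^{k\lceil cq\rceil},\qquad
u\longmapsto\operatorname{tr}\big(uf^{\lceil cq\rceil}\big)
\]
is surjective at $x$, where $l=(n+1)q-n-j\lceil cq\rceil$. So
$F^{e*}\Omega\otimes H^{k_2}$ is generically generated by global sections, for
$k_2=k\lceil cq\rceil+m_0l$. Choosing $n$ of these sections and taking exterior
powers gives a generic isomorphism
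\[
\psi:F^{e*}G\lra(H^{ik_2})^{\oplus g}.
\]

Next put $k_1=k_0\lceil nq/j_0\rceil$. Then $H^{k_1}$ separates $nq$-jets at
any $y\in U'(\Bbbk)$. In particular, $H^0(H^{k_1})$ surjects onto
$H^{k_1}/\fom_y^{[q]}H^{k_1}$, which is the fibre of $F^e_*H^{k_1}$ at $y$. Let
$\VV$ be a subspace mapping isomorphically onto one such fibre, so that
$M=\dim\VV=q^n$. Set $k_3=k_1+ik_2$ and
\[
W=\big(F^e_*H^{k_3}\big)^{\oplus g}.
\]
The composition
\begin{equation}
\label{evaluation}
\VV\otimes G\lra F^e_*H^{k_1}\otimes G=F^e_*\big(H^{k_1}\otimes F^{e*}G\big)
\stackrel{\psi}{\lra}W
\end{equation}
is generically an isomorphism. This is hypothesis (2) of Proposition~\ref{h1}.
By Proposition~\ref{consequences} and \eqref{choice-c},
\begin{equation}
\label{slope}
k_3d/q\le\mu-\delta/2\qquad\text{for }q\gg0 .
\end{equation}

\subsection{The remaining hypotheses}
Since $Y_t$ is Cohen--Macaulay and $Y_t\setminus U_t$ has codimension at least
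three, we have $H^1(U_t,H^{k_3})=H^1(Y_t,H^{k_3})$. Thus $H^1(U_t,W)=0$ for
$q\gg0$, by Serre vanishing.

The powers of the ideal of the diagonal filter $F^{e*}F^e_*H^{k_3}$. The graded
pieces are $H^{k_3}\otimes\bar S^a\Omega$ for $0\le a\le n(q-1)$, where
$\bar S^\bullet\Omega$ is the symmetric algebra modulo the $q$th powers of
linear forms. By openness of semistability, $\Omega$ is semistable on a general
complete intersection curve $\Gamma\subset U_t$. By
\cite[Corollary~2.5]{La04},
\[
\mu_{\max}(F^{e'*}\Omega|_\Gamma)\le c_0\,p^{e'-1}\qquad\text{for all }e',
\]
where $c_0$ depends only on $n$ and the genus of $\Gamma$. Hence
$F^{e'*}\Omega|_\Gamma$ embeds in the sum of $n$ copies of a line bundle of
degree $c_0p^{e'-1}+O(1)$. Applying $\bar S^a$ and letting $e'\to\infty$ gives
$\mu_{\max}(\bar S^a\Omega|_\Gamma)\le ac_0/p$. Now restrict a subsheaf of
$W_K$ to a general $\Gamma$ and pull it back by $F^e$. We obtain
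\[
\mu_{\max}(W_K)\le\frac{k_3d}q+\frac{nc_0}{p\,d^{n-1}}.
\]
By \eqref{slope} this is at most $\mu$, provided $p$ was chosen large. This
gives hypothesis (1).

Each $\det\bar S^a\Omega$ is a power of $\det\Omega$, hence trivial. The
filtration therefore shows that $(\det W)^q\cong H^{gMk_3}$. So the determinant
of \eqref{evaluation} defines a divisor $Z\sim_\QQ(gMk_3/q)H$. By
Lemma~\ref{small} and \eqref{slope}, its coefficients are at most
$gM\mu/R\le M/(2g)$. The corank of \eqref{evaluation} at a general point of a
prime divisor is at most the coefficient of that divisor in $Z$. This gives
hypothesis (3).

\subsection{Proof of Theorems~\ref{general} and~\ref{volume}}
Apply Proposition~\ref{h1} with the largest admissible $r$. As $q\to\infty$,
the ratio $gM/r$ tends to $(n+1)g^2$. Since $(1+\frac1n)\tau\mu'\le\nu$,
Lemma~\ref{compare} yields Theorem~\ref{general}.

For Theorem~\ref{volume} take $i=1$, so that $g=n$. The lower limit for $\nu$
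is $5n+14+\frac{13}n+\frac4{n^2}$. For $n\ge5$ we can therefore choose $\nu$
with
\[
\nu\le5n+17,\qquad(n+1)\nu\le5n^2+19n+31 .
\]
This gives
\[
h^{n-1,1}(X)\le n^2(n+1)^2\binom{6n+17}n+n\binom{5n^2+20n+31}n .
\]
For $n\ge5$ we have $5n^2+20n+31\ge5(6n+17)$ and $5^n\ge n^2(n+1)^2$. So the
first summand is at most $\binom{5n^2+20n+31}n$, and the total is at most
$N(n)$.\qed

%===========================================================
\section{Minimal classes control the big cone}
\label{sec-orbits}

\subsection{Results from the literature}
We use the following four theorems.

\begin{theorem}[{\cite[Corollaries~1.4 and~1.6]{Bi23}}]
\label{birkar}
Consider projective klt varieties $Z$ of dimension $n$ with $K_Z\sim0$. There
is $m_1$, depending only on $n$, such that $|m_1D|$ is birational for every big
integral divisor $D$ on $Z$. For each $v$, the couples
$(Z,\operatorname{Supp}E)$ with $E$ effective, integral, nef and big of volume
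at most $v$ form a bounded family.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{CDK95}}]
\label{cdk}
In a polarized integral variation of Hodge structure of weight zero on a smooth
variety $S$, the integral Hodge classes of bounded norm form an algebraic
variety that is finite over $S$.
\end{theorem}

\begin{theorem}[{\cite{Ka85}, see also \cite[\S\S2--3]{Am05}}]
\label{isotrivial}
Let $\shW\to S$ be a smooth projective family of $n$-folds whose geometric
generic fibre is birational to a variety with canonical singularities and
trivial canonical class. If the line $H^{n,0}(\shW_s)\subset H^n(\shW_s,\CC)$
is locally constant, then $\shW$ is birational to a product after a generically
finite base change.
\end{theorem}

\begin{theorem}[{\cite[4.1, 4.14, 4.15]{Lo14}}]
\label{looijenga}
Let $\Lambda$ be a lattice, and let $C\subset\Lambda_{\mathbb R}$ be an open
convex cone whose closure contains no line. Let $\mathcal G\subset GL(\Lambda)$
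be a subgroup preserving $C$. Suppose that $\mathcal G$ has finitely many
orbits on the extreme points of the convex hull of $C\cap\Lambda$. Then
$\mathcal G$ is finitely presented, and it acts on the convex hull of
$\overline C\cap\Lambda_\QQ$ with a rational polyhedral fundamental domain.
\end{theorem}

\subsection{Finiteness of orbits}

\begin{proposition}
\label{orbits}
For every Calabi--Yau manifold $X$ and every $v$, the minimal classes of volume
at most $v$ form finitely many $\Bir(X)$-orbits.
\end{proposition}

\begin{proof}
Suppose that $D_1,D_2,\ldots$ are such classes and lie in distinct orbits.
Choose $B_a\in|m_1D_a|$. Let $\phi_a:X\dashrightarrow Z_a$ be a $D_a$-minimal
model program, and put $E_a=\phi_{a*}B_a$. By Theorem~\ref{birkar}, the couples
$(Z_a,\operatorname{Supp}E_a)$ are the fibres over points $s_a$ of a family
$(\shZ,\mathcal E)\to S$ of finite type.

Pass to a subsequence and replace $S$ by a minimal closed subset that contains
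$s_a$ for infinitely many $a$. Then $S$ is irreducible, and every dense open
subset contains all but finitely many $s_a$. So we may shrink $S$ and replace
it by generically finite covers. In particular, we may assume that $S$ is
smooth, that all fibres have canonical singularities and trivial canonical
class, and that there is a simultaneous projective resolution $\shW\to S$.

Let $\Theta\subset H^n(X,\ZZ)/\text{torsion}$ be the smallest saturated Hodge
substructure whose complexification contains $H^{n,0}$. Together with its
intersection form it is a birational invariant, because pullback under a
birational morphism is a split isometric embedding. It lies in the primitive
cohomology for any polarization, since $H^{n,0}$ does. So for each $a$ there is
an isometric embedding of Hodge structures
\[
\Theta\lra H^n_{\mathrm{prim}}(\shW_{s_a},\ZZ)/\text{torsion}.
\]
These are Hodge classes of one fixed norm in the variation
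$\Hom(\Theta,H^n_{\mathrm{prim}})$. By Theorem~\ref{cdk}, some component of the
locus of such classes dominates $S$. We may take it to consist of isometric
embeddings, as this condition is preserved by parallel transport. Over this
component the line $H^{n,0}(\shW_s)$ is the image of $\Theta^{n,0}$ under a flat
map, so it is locally constant. By Theorem~\ref{isotrivial} we may assume that
there is a birational map $\chi:X\times S\dashrightarrow\shZ$ over $S$.

Choose an open set $O\subset X\times S$ that $\chi$ maps isomorphically onto an
open subset of $\shZ\setminus\mathcal E$. After shrinking $S$, it meets every
fibre. Replace $D_a$ and $B_a$ by their images under
$\chi_{s_a}^{-1}\circ\phi_a\in\Bir(X)$, so that now $\phi_a=\chi_{s_a}$. Each
component of $B_a$ is either contracted by $\phi_a$ or mapped into
$\operatorname{Supp}E_a$. It therefore lies in $X\setminus O_{s_a}$. Thus the
components of all $B_a$ have bounded degree, and they lie in finitely many
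numerical classes $A_1,\ldots,A_l$.

Write $m_1D_a=\sum_b n_{ab}A_b$ with $n_{ab}\in\NN$. By Dickson's lemma there
are $a<a'$ with $n_{ab}\le n_{a'b}$ for all $b$. Then $D_{a'}-D_a$ is
pseudoeffective. Since $D_{a'}$ is minimal and $D_a$ is big, we get
$D_a=D_{a'}$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
\label{subsec-proof-main}
By Theorem~\ref{volume}, every minimal class on $X$ has volume at most $v(n)$.

(1) Let $D$ be a big integral class that is not minimal, so that $D-A$ is big
for some non-zero pseudoeffective $A\in N^1(X)$. Then $D$ is the midpoint of
the big integral classes $D\pm A$. Hence every extreme point of the convex hull
of the big integral classes is minimal. Proposition~\ref{orbits} and
Theorem~\ref{looijenga} now give a rational polyhedral fundamental domain $\Pi$.

(2) By Theorem~\ref{looijenga}, the image of $\Bir(X)$ in $GL(N^1(X))$ is
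finitely presented. The kernel consists of automorphisms fixing an ample class,
and it is finite because $H^0(X,T)=0$. So $\Bir(X)$ is finitely presented.

The relative interior of each face of $\Pi$ lies in the relative interior of a
single face of $\Bg^+(X)$. Hence the faces of $\Bg^+(X)$ form finitely many
orbits. To a fibration on a minimal model, attach the face whose relative
interior contains the pullback $A$ of an ample class from the base. Suppose that
two fibrations, with classes $A$ and $A'$, have the same face. Then
$A'\preceq mA$ for some $m$. A general complete intersection curve in a general
fibre of the first fibration moves in a covering family, avoids any given set
of codimension two, and has degree zero on $A$. So it has degree zero on $A'$,
and the second fibration contracts it. By symmetry the two fibrations have the
same general fibres.

(3) Minimal classes exist, since subtracting a non-zero pseudoeffective integral
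class lowers the degree with respect to an ample divisor by at least one. Let
$D$ be minimal, and let $X\dashrightarrow Z$ be a $D$-minimal model program. By
Theorem~\ref{birkar}, the variety $Z$ lies in a bounded family depending only
on $n$. The Hodge numbers of $X$ are, up to sign, the coefficients of the
stringy $E$-function of $Z$ \cite{Ba98}. This function is computed from a log
resolution, so it takes finitely many values on a bounded family.\qed

%===========================================================
\end{document}
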